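\documentclass[10pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Sw}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\CT}{\operatorname{CT}}

\title[The truncated Siegel--Weil formula]{The Truncated Siegel--Weil Formula\\ (The Complete Expansion)\\ and the Rallis Inner Product Formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
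We determine the asymptotic expansion, to all orders, of the divergent theta integral over a truncated fundamental domain, for Hermitian spaces over any division algebra with involution over a number field. For orthogonal, symplectic and unitary groups, the coefficients are given by Siegel Eisenstein series. The first and second term identities, the latter in an exact form, account for two of the terms. As a corollary, we obtain a Rallis inner product formula with no first occurrence hypothesis.
\end{abstract}
\maketitle

\section{\bf Introduction}

The Siegel--Weil formula says that the average of a theta function over an isometry group is an Eisenstein series. For many dual pairs this average diverges, and it is customary to replace it by a regularized substitute. This paper is about the divergent integral itself. We first recall what is known.

\subsection{\bf The theta integral.}
Let $F$ be a number field with ring of adeles $\A$. Let $D$ be a finite-dimensional division algebra with an involution $*$ whose fixed field in the center is $F$. Let $V$ be a nondegenerate $\epsilon$-Hermitian space over $D$, of dimension $m$ and Witt index $r$, with isometry group $H$. For $n\ge1$, let $G_n$ be the isometry group of the split $-\epsilon$-Hermitian space of dimension $2n$, or its metaplectic cover if $V$ is a quadratic space of odd dimension. Put
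\[
\epsilon_0=\frac{2\dim_F\{x\in D: x^*=\epsilon x\}}{\dim_FD}-1,\qquad \ell=m-n-\epsilon_0,\qquad s_0=\frac{\ell}{2}.
\]
Thus $\epsilon_0=1,-1,0$ in the orthogonal, symplectic and unitary cases, where ``unitary'' means that $*$ is of the second kind and $D$ has any degree. In the remaining, quaternionic, case $\epsilon_0=\pm\frac12$.

The Weil representation $\omega$ of $G_n(\A)\times H(\A)$ acts on $\Sw(V(\A)^n)$, and
\[
\theta(g,h;\phi)=\sum_{x\in V^n}(\omega(g)\phi)(h^{-1}x).
\]
By Weil \cite{We1}, the integral of $\theta$ over $[H]=H(F)\backslash H(\A)$ converges if $r=0$ or $\ell>r$. One wants to compare it with the Siegel Eisenstein series attached to the section $\Phi(\phi)(g)=\omega(g)\phi(0)$, which we expand as
\[
E(s_0+s,\Phi(\phi))=A_{-1}(\phi)s^{-1}+A_0(\phi)+\cdots .
\]

\subsection{\bf First and second term identities.}
The comparison in the convergent range, and for a regularized integral when $\ell\le0$, is due to Weil, Kudla--Rallis, Ikeda, Ichino, Yamana and others \cite{We1,KR1,KR2,Ik,I1,I2,Y1,Y2,Y3}. In the second term range $1\le\ell\le r$, with $D$ commutative and $r\le n$, Gan, Qiu and Takeda \cite{GQT} proved identities of the form
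\begin{equation}\label{E:GQT}
A_{-1}=B_{-2},\qquad A_0\equiv B_{-1}-\kappa B_0'\pmod{\operatorname{Im}A_{-1}}.
\end{equation}
Here the $B_d$ are Laurent coefficients of the Kudla--Rallis integral, in which $\theta$ is made rapidly decreasing by an auxiliary operator and is then paired with an Eisenstein series on $H$. The term $B'_0$ comes from the complementary space. Lu \cite{Lu} has treated the same range for unitary groups with $D$ noncommutative.

These results do not describe the integral of $\theta$ over a large part of $[H]$. That question has been studied in low rank. Zagier's method \cite{Za} applies to $H=\operatorname{SL}_2$; see also Getz \cite{Ge}. Gutierrez Terradillos \cite{Gu} treats signature $(2,1)$. Florakis and Pioline \cite{FP} treat the spherical theta function for $H=\Sp_{2h}$ over $\Q$ with $h\le3$.

\subsection{\bf Purpose of this paper.}
\emph{We compute the truncated theta integral up to an error smaller than every exponential, for all $D$, $m$, $n$ and $r$. Outside the quaternionic case, we identify its coefficients with Siegel Eisenstein series exactly, without passing to a quotient.}

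\subsection{\bf Truncation and regularization.}
Fix a maximal compact subgroup $K\subset H(\A)$, and a $K$-stable lattice and Euclidean norm for $V$. Each $h\in H(\A)$ then determines a Euclidean lattice $(L_h,\|\cdot\|_h)$ in $V$, and a $D$-subspace $X\subset V$ has the degree
\[
\deg_hX=-\log\operatorname{covol}(X\cap L_h).
\]
Given $T_1\ge\dots\ge T_r$, put $p(j)=T_1+\dots+T_j$ and
\[
[H]_p=\{h\in[H]:\ \deg_hX\le p(\dim X)\text{ for all totally isotropic }X\}.
\]
These sets exhaust $[H]$ as $T_r\to\infty$. They are the lattice-theoretic form of Arthur's truncated domains \cite{Ar}, except that we allow the $T_i$ to coincide.

For $0\le j\le r$, let $V_j$ be $V$ with $j$ hyperbolic planes \emph{removed}. Let $\phi_j\in\Sw(V_j(\A)^n)$ be the Ikeda transform \eqref{E:ikeda} of $\phi$, and let $\kappa_{ij}>0$ be the measure constants of \S\ref{SS:meas}. Set
\[
\vartheta(h)=\sum_{x\in L_h}e^{-\pi\|x\|_h^2},\qquad
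\cZ(z,\phi)(g)=\int_{[H]}\theta(g,h;\phi)\,\vartheta(h)^{-z}\,dh .
\]
We shall see that this integral converges for $\operatorname{Re}z\gg0$, that it continues meromorphically, and that one may define
\begin{equation}\label{E:J}
J(\phi)=\begin{cases}
\big(\cZ(z,\phi)-\kappa_{0\ell}\,z^{-1}\cZ(z,\phi_\ell)\big)\big|_{z=0}&\text{if }\ell\in\{1,\dots,r\},\\
\cZ(0,\phi)&\text{otherwise.}
\end{cases}
\end{equation}
The map $J$ is $G_n(\A)$-equivariant. In $J(\phi_j)$, the numbers $\ell$ and $r$ are replaced by $\ell-2j$ and $r-j$.

Finally, put $C_0=1$, and for $1\le j\le r$ put
\begin{equation}\label{E:C}
C_j(\nu,p)=\sum_{0=j_0<j_1<\dots<j_k=j}(-1)^k\prod_{i=1}^k
\kappa_{j_{i-1}j_i}\,\frac{e^{-(j_{i+1}-j_{i-1})\,p(j_i)}}{j_{i+1}-j_{i-1}},
\qquad j_{k+1}:=\nu-j .
\end{equation}
If $j'=\ell-j$ is an integer with $0\le j'<j$, let
\[
c_j(p)=\big(C_j(\ell+z,p)+\kappa_{j'j}\,z^{-1}C_{j'}(\ell+z,p)\big)\big|_{z=0}.
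\]
Otherwise let $c_j(p)=C_j(\ell,p)$. Each $c_j(p)$ is an exponential polynomial in $T_1,\dots,T_r$.

\subsection{\bf The main results.}

\begin{Thm}[{\bf Complete expansion}]\label{T:exp}
Let $D$, $V$ and $n$ be arbitrary, with $r\ge1$, and fix $0<\alpha<1$. For all $\phi\in\Sw(V(\A)^n)$, $g\in G_n(\A)$ and $N>0$,
\[
\int_{[H]_p}\theta(g,h;\phi)\,dh=\sum_{j=0}^rc_j(p)\,J(\phi_j)(g)+O(e^{-NT_r})
\]
as $T_r\to\infty$ with $T_r\ge\alpha T_1$. On a Siegel set, the implied constant grows at most polynomially in $g$. The purely polynomial part of the sum is $J(\phi)+p(\ell)\kappa_{0\ell}J(\phi_\ell)$ if $\ell\in\{1,\dots,r\}$, and $J(\phi)$ otherwise.
\end{Thm}

When $\ell$ is a positive integer, we define in \eqref{E:Psi} an explicit section $\Psi_s(\phi)$, holomorphic near $s=0$, with $\Psi_0(\phi)=\Phi(\phi)$. Its derivative at $0$ has the form $-\frac12\Phi(\phi^\dagger)$ with $\phi^\dagger\in\Sw(V(\A)^n)$.

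\begin{Thm}[{\bf Truncated Siegel--Weil formula}]\label{T:SW}
Suppose that $\ell\in\{1,\dots,r\}$, and let $\beta=\beta_\ell$ be the constant \eqref{E:beta}. For every $\phi$,
\[
\kappa_{0\ell}J(\phi_\ell)=A_{-1}(\phi),\qquad
J(\phi)=A_0(\phi)-A_{-1}\big(\beta\phi+\tfrac12\phi^\dagger\big).
\]
Thus the purely polynomial part of the truncated theta integral is
\[
\CT_{s=0}\ e^{(p(\ell)-\beta)s}\,E(s_0+s,\Psi_s(\phi)),
\]
where $\CT$ denotes the constant term of the Laurent expansion.
\end{Thm}

The proof also recovers the formula $J=A_0$ for integers $\ell>r$. For integers $\ell\le0$, the map $J$ is the Kudla--Rallis regularization, and so it is given by the known first term identities (Theorem \ref{T:known}). Now apply these statements to each $V_j\neq0$. Outside the quaternionic case, we find that $J(\phi_j)$ \emph{is a Laurent coefficient of a Siegel Eisenstein series at} $s_0-j$. If $V_j=0$, then $J(\phi_j)$ is a multiple of a character.

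The identities \eqref{E:GQT} correspond to the two polynomial terms of the expansion. Modulo $\operatorname{Im}A_{-1}$, the second formula of Theorem \ref{T:SW} reads $A_0\equiv J$. So $J$ is an equivariant lift of the right side of the congruence in \eqref{E:GQT}, and we evaluate it exactly, without assuming $r\le n$. The other terms of the expansion include all those which diverge exponentially. They give a form of Weil's criterion for an individual $\phi$.

\begin{Cor}[{\bf Convergence criterion}]\label{C:conv}
Take $p(j)=jT$. The integral of $\theta(g,h;\phi)$ over $[H]_p$ has a finite limit as $T\to\infty$ if and only if $J(\phi_j)(g)=0$ for all $j\ge\max(1,\ell)$. The limit is then $J(\phi)(g)$.
\end{Cor}

In Theorem \ref{T:Rallis} we deduce a formula for the truncated inner product of theta lifts of any cuspidal representation. It shows in particular that the Rallis inner product formula of \cite{GQT} holds whenever the lift is square-integrable, even if it is not cuspidal.

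In the quaternionic case $\ell$ is not an integer. The $c_j(p)$ are then sums of pure exponentials, and the $J(\phi_j)$ are invariant regularized theta integrals. Their relation to Eisenstein series is the subject of \cite{Y3}, and we do not revisit it.

Our truncation uses the slope formalism of Harder--Narasimhan, Stuhler and Grayson \cite{Gr}; compare \cite{Ch}. Reading a regularized integral off an exponential polynomial goes back to \cite{Ar,JLR}. The proof of Theorem \ref{T:SW} takes constant terms, starting from the case $\ell=0$; this induction is the idea of \cite{GT,GQT}. What makes each step exact here is the weight $\vartheta^{-z}$, which in effect replaces $n$ by the complex number $n-z$.

\section{\bf Notation and Preliminaries}

\subsection{\bf Spaces and groups.}
Subspaces and dimensions are taken over $D$, and ``isotropic'' means totally isotropic. Put $\delta=\dim_\Q D$. For $a\in\GL(X)(\A)$, let $|a|$ be the module of $a$ on $X(\A)$.

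Fix a Witt decomposition of $V$ and an isotropic flag $X_1\subset\dots\subset X_r$, so that
\[
V=X_j\oplus V_j\oplus X_j^*,\qquad V_j\cong X_j^\perp/X_j .
\]
Let $H_j$ be the isometry group of $V_j$. The stabilizer $P_j$ of $X_j$ has Levi factor $\GL(X_j)\times H_j$ and modulus character $|a|^{m-j-\epsilon_0}$.

We take $K$ in good position (\cite[I.1.4]{MW}, \cite[\S2.2]{GQT}). Thus $H(\A)=P_j(\A)K$, and $K\cap P_j(\A)$ is the product of its intersections with the unipotent radical, with $\GL(X_j)(\A)$ and with $H_j(\A)$. The groups $K_j=K\cap H_j(\A)$ have the same properties.

\subsection{\bf Lattices and slopes.}
Fix a $K$-stable compact open subgroup $\hat L\subset V(\A_f)$ and a $K$-invariant Euclidean norm on $V_\infty=V\otimes_\Q\R$. Put
\[
L_h=V\cap h_f\hat L,\qquad \|x\|_h=\|h_\infty^{-1}x\|.
\]
Subquotients of $V$ carry the subquotient lattice and norm, and $\deg(X/Y)=\deg X-\deg Y$. Taking $h=1$, we obtain $K_j$-stable data for $V_j$, so everything said about $V$ applies to $V_j$. Put $d_j=\deg_1X_j$.

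Only finitely many subspaces have degree above a given bound, and
\begin{equation}\label{E:super}
\deg(X+Y)+\deg(X\cap Y)\ge\deg X+\deg Y ;
\end{equation}
see \cite{Gr}. The slope of $X\ne0$ is $\deg X/\dim X$. Let $\mu(h)$ be the maximum of $0$ and the slopes of all nonzero subspaces. Let $\cP_T=\cP_T(h)$ be the set of subspaces all of whose nonzero quotients have slope $>T$. It contains $0$, and we order it by inclusion. For $\dim X\le r$, write $X\le p$ if $\deg Y\le p(\dim Y)$ for every $Y\subset X$.

Implied constants below never depend on $h$.

\begin{Lem}\label{L:lat}
There are constants $T_0,C>0$ with the following properties.
\begin{enumerate}
\item[(i)] Nonzero vectors of $L_h$ have length $\gg e^{-\mu(h)/\delta}$. Every $X\in\cP_T$ is spanned over $\Q$ by vectors of $L_h$ of length $\ll e^{-T/\delta}$.
\item[(ii)] For $T\ge T_0$, the members of $\cP_T$ are isotropic and are spanned by vectors of $L_h$ of length $\le1$. Moreover $\#\cP_T\ll e^{C\mu(h)}$.
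\item[(iii)] $\cP_T$ is closed under sums. If $X\in\cP_T$ and $X\subset X'$, then $X'\in\cP_T$ if and only if all nonzero quotients of $X'/X$ have slope $>T$.
\item[(iv)] Let $X^+$ be the largest member of $\cP_T$ contained in $X$. It is the only $Y\in\cP_T$ in $X$ such that $X/Y$ has no subspace of slope $>T$. If $T_0\le T\le T_r$, then $X\le p$ if and only if $X^+\le p$ (for $\dim X\le r$), and $h\in[H]_p$ if and only if $V^+\le p$.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) Some order of $D$ preserves $\hat L$. Since $h$ commutes with $D$, a fixed basis of this order preserves $L_h$ and acts with bounded norm. So for $0\ne x\in L_h$ we have $e^{-\mu(h)}\le\operatorname{covol}(xD\cap L_h)\ll\|x\|_h^\delta$.

Likewise, a nonzero vector $\xi$ in the dual lattice of $X\cap L_h$ spans over $D$ the dual of a one-dimensional quotient $X/Y$, and $e^T<e^{\deg(X/Y)}\ll\|\xi\|^\delta$. Mahler's transference theorem now gives the second assertion.

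(ii) The values of the Hermitian form on $L_h$ lie in a fixed lattice of $D$ and are $\ll\|x\|_h\|y\|_h$. Hence the form vanishes on short vectors. By (i), $L_h$ has $\ll e^{m\mu(h)}$ vectors of length $\le1$, and this bounds $\#\cP_T$.

(iii) By \eqref{E:super}, $X\in\cP_T$ if and only if the passage from $Y$ to $Y+X$ strictly increases $\deg-T\dim$ for every $Y\not\supset X$. Both assertions follow.

(iv) If $X/X^+$ had a subspace of slope $>T$, one of maximal slope would enlarge $X^+$, by (iii). Uniqueness follows from the criterion just given. If $X^+\le p$ and $Y\subset X$ has dimension $\le r$, then
\[
\deg Y\le\deg(Y\cap X^+)+\deg\big((Y+X^+)/X^+\big)\le p(\dim Y),
\]
because $T\le T_r$. This proves the last two assertions.
\end{proof}

\subsection{\bf Measures.}\label{SS:meas}
We give $K_j$ and $[H_j]$ volume $1$, except that any Haar measure may be used when $H_j=\OO_{1,1}$. In all cases $e^{-\mu}$ is integrable on $[H_j]$. Vector groups carry Tamagawa measures.

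An element $a\in\GL(X_j/X_i)(\A)$ determines a Euclidean lattice in $X_j/X_i$, whose degree we call $\deg a$. We normalize $da$ so that $\deg$ pushes the measure on $[\GL(X_j/X_i)]$ forward to Lebesgue measure.

By a \emph{lattice function} we mean a measurable isomorphism invariant $A$ of $D$-spaces equipped with a Euclidean lattice. For $\nu\in\C$, define an upper triangular matrix $\cM(A)$, indexed by $0\le i,j\le r$, by $\cM_{ii}(A)=A(0)$ and
\[
\cM_{ij}(A)=\kappa_{ij}\int_{[\GL(X_j/X_i)]}A(a)\,e^{(i+j-\nu)\deg a}\,da\qquad(i<j).
\]
The constants $\kappa_{ij}$ are fixed as follows. Let $u$ be a function on $[H_j]/K_j$. Given $h$ and an isotropic $X=\gamma^{-1}X_j$ with $\gamma\in H(F)$, write $u(X^\perp/X)$ for the value of $u$ at the $H_j$-component of $\gamma h$ in the Iwasawa decomposition. Put $\lambda=m-\epsilon_0-\nu$. By unfolding and the Iwasawa decomposition, there is a unique $\kappa_{0j}>0$ such that
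\begin{equation}\label{E:iw}
\int_{[H]}\ \sum_{\substack{X\text{ isotropic}\\ \dim X=j}}A(X)\,e^{\lambda\deg X}\,u(X^\perp/X)\,dh=\cM_{0j}(A)\int_{[H_j]}u .
\end{equation}
We define $\kappa_{ij}$ by the same formula for $V_i$, with the same $\lambda$ and with $\cM_{ij}$ on the right.

Put $(A*B)(X)=\sum_{Y\subset X}A(Y)B(X/Y)$. The left side of \eqref{E:iw} for $A*B$ can also be evaluated by applying \eqref{E:iw} to $Y$ and then to $X/Y\subset Y^\perp/Y$. Hence
\begin{equation}\label{E:hall}
\cM(A*B)=\cM(A)\cM(B)
\end{equation}
whenever the integrals on the right converge absolutely.

\subsection{\bf Weil representation and Ikeda's map.}
We fix an additive character, and one splitting character $\chi$ for the whole Witt tower, as in \cite[\S2.8]{GQT} and \cite{Y2}. The Ikeda transform is
\begin{equation}\label{E:ikeda}
\phi_j(x)=e^{-nd_j}\int_K\int_{X_j(\A)^n}\phi(k^{-1}(x+y))\,dy\,dk,\qquad x\in V_j(\A)^n .
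\end{equation}
It is transitive along the tower and $G_n(\A)$-equivariant. For this see \cite[\S\S2.7--2.8]{GQT}; the argument, by passage to the mixed model, is the same for every $D$. Note that $\phi_0$ is the $K$-average of $\phi$.

Let $\phi^\circ=\one_{\hat L}\otimes e^{-\pi\|\cdot\|^2}\in\Sw(V(\A))$. Its theta function is $\vartheta$. Our normalization makes $\phi^\circ_j$ the corresponding Gaussian for $V_j$.

\section{\bf Truncation}

In this section we prove the expansion for any function which behaves at infinity like a theta function. The extra generality is needed in \S\ref{SS:add}.

\subsection{\bf Systems.}
A \emph{system of exponent $\lambda$} is a collection $f=(f_X)$ of measurable right $K$-invariant functions on $H(\A)$, indexed by the isotropic subspaces $X$, such that:
\begin{itemize}
\item $f_{\gamma X}(\gamma h)=f_X(h)$ for $\gamma\in H(F)$;
\item $f_X(bh)=|a|^\lambda f_X(h)$ if $b\in H(\A)$ stabilizes $X(\A)$, acts on it by $a$, and acts trivially on $(X^\perp/X)(\A)$.
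\end{itemize}
In particular $f_0$ is a function on $[H]$. The system induces a system $f^{(j)}$ on $V_j$ of the same exponent, namely
\[
f^{(j)}_Y=e^{-\lambda d_j}f_{X_j+Y}|_{H_j(\A)}.
\]
We call $f$ \emph{admissible} if the following estimates hold for $f$, and likewise for every $f^{(j)}$. For some $C$ and all $\alpha,N>0$,
\begin{equation}\label{E:adm}
f_X(h)\ll e^{C\mu(h)},\qquad f_X(h)-f_{X+Z}(h)\ll_{\alpha,N}e^{-N\mu(h)}
\end{equation}
whenever $X\in\cP_{T_0}(h)$ and $Z\in\cP_{T_0}(h)\cap\cP_{\alpha\mu(h)}(h)$.

An \emph{admissible family} consists of admissible systems $f(z)$ of exponent $\lambda-z$, entire in $z$, for which these estimates are locally uniform in $z$.

\subsection{\bf The modified kernel.}
Let $f$ be admissible and let $T_0\le T\le T_r$. Write $\one_{\le p}$ and $\one_{>T}$ for the lattice functions which indicate the conditions $X\le p$ and $X\in\cP_T$. When $p(j)=jT$ we write $T$ in place of $p$.

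By M\"obius inversion, there is a unique function $w_p$ on $\cP_T(h)$ such that
\begin{equation}\label{E:mob}
\sum_{X\in\cP_T,\ X\subset Y}w_p(X)=\one_{\le p}(Y)\qquad(Y\in\cP_T).
\end{equation}
Put
\[
k^p(f)(h)=\sum_{X\in\cP_T(h)}w_p(X)f_X(h).
\]
This does not depend on $T$. Indeed, by Lemma \ref{L:lat}(iv), the solution on $\cP_{T_r}$, extended by zero, solves \eqref{E:mob} on $\cP_T$.

\begin{Prop}\label{P:kernel}
Let $0<\alpha<1$ and $T_r\ge\alpha T_1$. On $[H]_p$ one has $k^p(f)=f_0$. Outside $[H]_p$ one has $k^p(f)\ll_{\alpha,N}e^{-N\mu}$, uniformly in $p$. Hence $k^p(f)$ is integrable, and
\[
\int_{[H]_p}f_0=\int_{[H]}k^p(f)+O(e^{-NT_r}).
\]
\end{Prop}

\begin{proof}
Take $T=T_r$. If $h\in[H]_p$, the right side of \eqref{E:mob} is always $1$. So $w_p$ is the indicator function of $X=0$.

Suppose that $h\notin[H]_p$, so that $\mu=\mu(h)>T_r$. There is a $Z\in\cP_T\cap\cP_{\alpha\mu}$ with $Z\not\le p$. If $\mu>T_1$, take a subspace of maximal slope. If $\mu\le T_1$, take $Z=V^+$.

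We now use the argument of Weisner's theorem on M\"obius functions. Put $w'(X')=\sum_{X+Z=X'}w_p(X)$. For $Y\in\cP_T$ containing $Z$,
\[
\sum_{Z\subset X'\subset Y}w'(X')=\sum_{X\subset Y}w_p(X)=\one_{\le p}(Y)=0 .
\]
By induction on $\dim Y$, we get $w'=0$. Therefore
\[
k^p(f)(h)=\sum_Xw_p(X)\big(f_X(h)-f_{X+Z}(h)\big).
\]
The sum $\sum_X|w_p(X)|$ is at most the number of chains in $\cP_T$, which is $\ll e^{C'\mu}$ by Lemma \ref{L:lat}(ii). Now apply \eqref{E:adm}.
\end{proof}

Let $w(X,X')$ be the M\"obius function of $\cP_T$. Then $w_p(X')=\sum_X\one_{\le p}(X)w(X,X')$, and in particular $w_T=w(0,\cdot)$. By Lemma \ref{L:lat}(ii) and (iii), the members of $\cP_T$ which contain a given $X\in\cP_T$ form the set $\cP_T$ of $X^\perp/X$. Hence
\[
k^p(f)=\sum_{X}(\one_{\le p}\one_{>T})(X)\,e^{\lambda\deg X}\,k^T(f^{(\dim X)})(X^\perp/X).
\]
Let $u(T)$ be the column vector with entries $u_j(T)=\int_{[H_j]}k^T(f^{(j)})$, and put $\nu=m-\epsilon_0-\lambda$. Formula \eqref{E:iw}, applied to $V$ and to each $V_i$, gives
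\begin{equation}\label{E:u}
\begin{aligned}
\int_{[H]}k^p(f)&=\sum_j\cM_{0j}(\one_{\le p}\one_{>T})\,u_j(T),\\
u(T')&=\cM(\one_{\le T'}\one_{>T})\,u(T)\qquad(T'\ge T).
\end{aligned}
\end{equation}
These matrices are entire in $\nu$, since the degree is bounded on the domains of integration.

\subsection{\bf The coefficients.}

\begin{Lem}\label{L:C}
For $j\ge1$ and $\operatorname{Re}\nu<j$, one has $\cM_{0j}(\one_{\le p})=C_j(\nu,p)$. The poles of $C_j$ are at most simple and lie at the points $\nu=j+j'$, where $j'$ is an integer with $0\le j'<j$. Moreover
\[
\operatorname{Res}_{\nu=j+j'}C_j(\nu,p)=-\kappa_{j'j}\,C_{j'}(j+j',p).
\]
\end{Lem}

\begin{proof}
Let $\dim X=j$ and $\deg X\le p(j)$. Put $e(Y)=\deg Y-p(\dim Y)$, and let $\mathcal D$ be the finite set of $Y\subset X$ with $e(Y)>0$. It contains neither $0$ nor $X$. Since $p$ is concave, $e$ satisfies the inequality \eqref{E:super}.

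Suppose that $\mathcal D$ is nonempty, and let $Z$ maximize $e$. Then $e(Y+Z)\ge e(Y)$ for all $Y\subset X$. So the inclusions $Y\subset Y+Z\supset Z$ contract the order complex of $\mathcal D$, and its reduced Euler characteristic vanishes. It follows that, for every $X$ of dimension $j$,
\[
\one_{\le p}(X)=\one[\deg X\le p(j)]\sum_{0\subsetneq Y_1\subsetneq\dots\subsetneq Y_k=X}(-1)^{k-1}\prod_{i<k}\one[\deg Y_i>p(\dim Y_i)].
\]
Put $t_i=\deg Y_i$ and $t_0=0$. Apply \eqref{E:hall} to products of functions of the differences $t_i-t_{i-1}$. It shows that the flags with $\dim Y_i=j_i$ contribute to $\cM_{0j}$ through the measure
\[
\prod_{i=1}^k\kappa_{j_{i-1}j_i}\,e^{(j_{i-1}+j_i-\nu)(t_i-t_{i-1})}\,dt_i
=\prod_{i=1}^k\kappa_{j_{i-1}j_i}\,e^{-(j_{i+1}-j_{i-1})t_i}\,dt_i .
\]
Integrating over $t_i>p(j_i)$ for $i<k$, and over $t_k\le p(j)$, gives \eqref{E:C}.

Only the last factor in \eqref{E:C} depends on $\nu$. It has a pole at $\nu=j+j'$ exactly when $j_{k-1}=j'$. At that point $j_k=\nu-j'$, so the other factors form the term of $C_{j'}$ attached to the shortened chain.
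\end{proof}

Let $C^T(\nu)$ be the meromorphic continuation of $\cM(\one_{\le T})$. By Lemma \ref{L:C} for each $V_i$, it is unipotent, and its $(i,j)$ entry is $e^{(j-i)(i+j-\nu)T}$ times a rational function of $\nu$.

Lemma \ref{L:lat}(iv) says that $\one_{\le p}=(\one_{\le p}\one_{>T})*\one_{\le T}$. So \eqref{E:hall} gives, first for $\operatorname{Re}\nu<0$ and then by continuation,
\begin{equation}\label{E:CC}
\begin{aligned}
C_j(\nu,p)&=\sum_i\cM_{0i}(\one_{\le p}\one_{>T})\,C^T_{ij}(\nu),\\
C^{T'}(\nu)&=\cM(\one_{\le T'}\one_{>T})\,C^T(\nu).
\end{aligned}
\end{equation}

\subsection{\bf The regularized integral of a system.}
Now let $f$ have exponent $n$, so that $\nu=\ell$. Let $B(z)$ be the unipotent matrix whose only nonzero entries off the diagonal are
\[
B_{ij}(z)=\kappa_{ij}/z\qquad(i<j,\ i+j=\ell).
\]
Then $B(z)^{-1}=B(-z)$. By Lemma \ref{L:C}, the unipotent matrix $C^T(\ell+z)B(z)$ is holomorphic at $z=0$; call its value $c^T$. Similarly, the row $(C_j(\ell+z,p))_j\,B(z)$ is holomorphic at $0$, with value $(c_j(p))_j$.

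By \eqref{E:u} and \eqref{E:CC}, the vector $(c^T)^{-1}u(T)$ is independent of $T$. We define $J(f)$ to be its entry of index $0$. Since the matrices are triangular, its entry of index $j$ is $J(f^{(j)})$.

\begin{Prop}\label{P:system}
Let $f$ be an admissible system of exponent $n$.
\begin{enumerate}
\item[(i)] One has $\int_{[H]}k^p(f)=\sum_jc_j(p)J(f^{(j)})$.
\item[(ii)] Let $f(z)$ be any admissible family with $f(0)=f$, such that the integrals $\cZ_j(z)=\int_{[H_j]}f(z)_0^{(j)}$ converge absolutely for $\operatorname{Re}z\gg0$. Then the $\cZ_j$ continue meromorphically to $\C$. If $\ell\notin\{1,\dots,r\}$, then $J(f)=\cZ_0(0)$. If $\ell\in\{1,\dots,r\}$, then
\[
J(f)=\big(\cZ_0(z)-\kappa_{0\ell}z^{-1}\cZ_\ell(z)\big)\big|_{z=0},\qquad J(f^{(\ell)})=\cZ_\ell(0).
\]
In each case the function evaluated is holomorphic at $0$.
\end{enumerate}
\end{Prop}

\begin{proof}
(i) Multiply the first identity in \eqref{E:CC} on the right by $B(z)$ and put $z=0$. Then use the first identity in \eqref{E:u}.

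(ii) Let $u(T,z)$ be the vector attached to $f(z)$; it is entire in $z$. The meromorphic vector $C^T(\ell+z)^{-1}u(T,z)$ is independent of $T$, by \eqref{E:u} and \eqref{E:CC}. For $\operatorname{Re}z\gg0$, let $T\to\infty$. Then $C^T\to1$, and $u_j(T,z)\to\cZ_j(z)$ by Proposition \ref{P:kernel}. So this vector is $(\cZ_j(z))_j$. Consequently
\[
B(-z)(\cZ_j(z))_j=\big(C^T(\ell+z)B(z)\big)^{-1}u(T,z)
\]
is holomorphic at $0$, with value $(J(f^{(j)}))_j$.
\end{proof}

Two consequences will be used. First, $J(f)$ can be computed from any such family through $f$. Second, $J(f)$ is a fixed linear combination of absolutely convergent integrals. So it commutes with integration over a compact set of parameters on which \eqref{E:adm} is uniform.

\section{\bf The Regularized Theta Integral}

\subsection{\bf A lattice sum.}
Fix an integer $M\ge1$. In the next lemma, $\phi\in\Sw(V(\A)^n)$ is supported in $V_\infty^n\times M^{-1}\hat L^n$ and is invariant under translation by $M\hat L^n$.

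\begin{Lem}\label{L:sum}
Put $\mu=\mu(h)$. Let $a:V^n\to\C$ satisfy $|a(x)|\le(1+\|x\|_h)^{C}$ on $M^{-1}L_h^n$. Then $\sum_x|a(x)\phi(h^{-1}x)|\ll e^{nm\mu}$.

Suppose further that $Z\in\cP_{T_0}\cap\cP_{\alpha\mu}$, and that the restriction of $a$ to $(Z^\perp)^n$ is invariant under translation by $Z^n$. Then
\[
\sum_{x\in V^n}a(x)\phi(h^{-1}x)=\int_{[Z^n]}\sum_{x\in(Z^\perp)^n}a(x)\phi(h^{-1}(x+y))\,dy+O(e^{-N\mu}).
\]
The implied constants are bounded by Schwartz seminorms of $\phi$ which depend only on $M,C,\alpha,N$.
\end{Lem}

\begin{proof}
By Lemma \ref{L:lat}(i), each unit ball contains $\ll e^{nm\mu}$ points of $M^{-1}L_h^n$. This gives the first bound.

Put $\rho=e^{-\alpha\mu/\delta}$, so that $Z$ is spanned by lattice vectors of length $\ll\rho$. A vector of $M^{-1}L_h$ outside $Z^\perp$ pairs nontrivially with one of these, and so it has length $\gg\rho^{-1}$. Hence the $x\notin(Z^\perp)^n$ contribute $\ll_k\rho^ke^{nm\mu}$ for every $k$.

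The integrand on the right is a smooth function $S(y)$ on the flat torus $Z_\infty^n/(Z\cap ML_h)^n$, whose diameter is $\ll\rho$. Its derivatives of order $k$ are $\ll_ke^{nm\mu}$, by the first bound. A function of mean zero on this torus is $\ll\rho$ times the supremum of its gradient, and all derivatives of $S$ have mean zero. Iterating, we see that $S(0)$ differs from the mean of $S$ by $\ll_k\rho^ke^{nm\mu}$. Now take $k$ large.
\end{proof}

\subsection{\bf The theta system.}
For isotropic $X$, put
\[
\theta_X(h;\phi)=\int_{[X^n]}\sum_{x\in(X^\perp)^n}\phi(h^{-1}(x+y))\,dy,\qquad \vartheta_X(h)=\theta_X(h;\phi^\circ).
\]
For $K$-invariant $\phi$, the $\theta_X$ form a system of exponent $n$. The induced system on $V_j$ is that of $\phi_j$.

Let $R_h(X)$ be the least $R\ge1$ such that $X$ is spanned over $\Q$ by vectors of $L_h$ of length $\le R$.

\begin{Prop}\label{P:theta}
For $K$-invariant $\phi$, the functions $f(z)_X=\theta_X(\cdot\,;\phi)\,\vartheta_X^{-z}$ form an admissible family. More generally, let $X$ be any isotropic subspace and $R=R_h(X)$. Then, locally uniformly in $z$,
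\begin{equation}\label{E:strong}
f(z)_X\ll(Re^{\mu})^C,\qquad f(z)_X-f(z)_{X+Z}\ll R^{C_N}e^{-N\mu}
\end{equation}
for all $Z\in\cP_{T_0}\cap\cP_{\alpha\mu}$ orthogonal to $X$. Here $C_N$ may depend on $N$ and $\alpha$.
\end{Prop}

\begin{proof}
In the integral defining $\theta_X$, we may take $y\in X_\infty^n$ with $\|y\|_h\ll R$. The seminorms of $\phi(\cdot+h^{-1}y)$ are then bounded by powers of $R$. Lemma \ref{L:sum}, with $a$ the indicator function of $(X^\perp)^n$, gives \eqref{E:strong} for $\theta_X$ and for $\vartheta_X$.

The terms with $x\in X$ show that $\vartheta_X\ge e^{\deg X}\ge R^{-m\delta}$, and the same lower bound holds for $X+Z$. So the mean value theorem gives \eqref{E:strong} for $\vartheta_X^{-z}$, and hence for the product.

If $X\in\cP_{T_0}$, then $R=1$, and $X\perp Z$ because $X+Z\in\cP_{T_0}$. The same argument applies to each $V_j$.
\end{proof}

\subsection{\bf Proof of Theorem \ref{T:exp} and Corollary \ref{C:conv}.}\label{SS:pf}
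Since $[H]_p$ and $\vartheta$ are right $K$-invariant, we may assume that $\phi$ is $K$-invariant. Poisson summation on a subspace of maximal slope gives $\vartheta\ge e^{\mu}$. Hence $\cZ(z,\phi)$ converges absolutely for $\operatorname{Re}z\gg0$.

Apply Proposition \ref{P:system}(ii) to the family of Proposition \ref{P:theta} for $\omega(g)\phi$. It shows that \eqref{E:J} makes sense, and that $J(\phi_j)(g)=J(f(0)^{(j)})$. The expansion now follows from Propositions \ref{P:kernel} and \ref{P:system}(i). On a Siegel set, one integer $M$ serves for all $\omega(g)\phi$, and their seminorms grow polynomially in $g$.

In \eqref{E:C}, a chain with $k\ge2$ carries the factor $e^{-j_2p(j_1)}$, and a chain with $k=1$ carries $e^{(j-\nu)p(j)}$. So, apart from $c_0=1$, the only purely polynomial term occurs in $c_\ell$, when $\ell\in\{1,\dots,r\}$. It is the value at $z=0$ of $\kappa_{0\ell}(1-e^{-zp(\ell)})/z$, namely $\kappa_{0\ell}p(\ell)$. This proves the theorem.

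Now let $p(j)=jT$ and $j\ge1$.
\begin{itemize}
\item If $j<\ell$, then $c_j(p)\ll Te^{-j(\ell-j)T}$.
\item If $j=\ell$, then $c_j(p)$ is $\kappa_{0\ell}\ell T$ plus a constant.
\item If $j>\ell$, then $c_j(p)$ is a constant times $e^{j(j-\ell)T}$. The constant is positive, because $c_j(p)$ is the convergent integral $\cM_{0j}(\one_{\le p})$.
\end{itemize}
The growth rates in the last two cases are distinct. So, for any numbers $a_j$, the sum $\sum_jc_j(p)a_j$ has a finite limit if and only if $a_j=0$ for all $j\ge\max(1,\ell)$, and the limit is then $a_0$. This proves the corollary. \qed

\subsection{\bf Two properties of $J$.}

\begin{Lem}\label{L:J}
\begin{enumerate}
\item[(i)] If $\ell\notin\{1,\dots,r\}$, then $J$ is $H(\A)$-invariant, and $J(\phi)$ equals the theta integral whenever the latter converges absolutely.
\item[(ii)] If $m\le n$, then $J((\phi^\circ)^{\otimes n})\ne0$.
\end{enumerate}
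\end{Lem}

\begin{proof}
(i) For $h_0\in H(\A)$, consider the family
\[
h\mapsto\int_K\theta_X(hkh_0;\phi)\,\vartheta_X(hkh_0)^{-z}\,dk .
\]
The proof of Proposition \ref{P:theta} shows that it is admissible, since right translation by $kh_0$ changes degrees by a bounded amount. At $z=0$ it is the system of the $K$-average of $\omega(h_0)\phi$. Its member for $X=0$ has integral $\cZ(z,\phi)(1)$. So Proposition \ref{P:system}(ii) gives the invariance.

If $\theta$ is integrable, the integral defining $\cZ(z,\phi)$ converges for $\operatorname{Re}z\ge0$, because $\vartheta\ge1$. Let $z\to0^+$.

(ii) Choose $x\in L_1^n$ whose entries span $V$. Take the Fourier coefficient of the theta system, along the unipotent radical of the Siegel parabolic, at the Gram matrix of $x$. We obtain an admissible system $f$ whose member $f_0$ is continuous, nonnegative and nonzero. For $X\ne0$ we have $f_X=0$, since vectors in $X^\perp$ have a Gram matrix of rank $<m$. So the corresponding Fourier coefficient of $J$ is $\int f_0>0$.
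\end{proof}

\subsection{\bf Adding a variable.}\label{SS:add}
Let $U\subset G_{n+1}$ be the unipotent radical of the standard parabolic subgroup with Levi factor $\GL_1(D)\times G_n$. We regard a real number $t>0$ as an archimedean scalar in $\GL_1(D)(\A)$, so that $|t|=t^\delta$.

Let $\phi\in\Sw(V(\A)^n)$ be $K$-invariant, and put $\tilde\phi=\phi^\circ\otimes\phi$. For $g\in G_n(\A)$,
\[
\omega(tg)\tilde\phi(e,x)=|t|^{m/2}\,\phi^\circ(et)\,\omega(g)\phi(x).
\]
Let $f(z)$ be the family of Proposition \ref{P:theta} for $\omega(g)\phi$, so that $\cZ_j(z)=\cZ(z,\phi_j)(g)$. Define
\[
\tilde f(z)_X(h)=\int_{[X]}\ \sum_{e\in X^\perp,\ (e,e)=0}\phi^\circ(h^{-1}(e+y)t)\,f(z)_{X+eD}(h)\,dy .
\]
For $0\le j<r$ we also need the Tate integral
\[
\xi_j(w)=\int_{[\GL(X_{j+1}/X_j)]}\ \sum_{0\ne e\in X_{j+1}/X_j}\phi^\circ_j(a^{-1}e)\,e^{-w\deg a}\,da .
\]
It converges for $\operatorname{Re}w>1$. By Poisson summation it is meromorphic, with simple poles at $0$ and $1$ only, and its residue at $0$ is $-1$ \cite[\S3.1]{We2}.

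\begin{Prop}\label{P:add}
\begin{enumerate}
\item[(i)] The $\tilde f(z)$ form an admissible family of exponent $n+1-z$.
\item[(ii)] The constant term of $J(\tilde\phi_j)$ along $U$ satisfies $J(\tilde\phi_j)_U(tg)=|t|^{m/2}J(\tilde f(0)^{(j)})$.
\item[(iii)] The integrals attached to $\tilde f(z)$ converge absolutely for $\operatorname{Re}z\gg0$, and they equal
\[
\tilde\cZ_j(z)=|t|^{-j}\Big(\cZ_j(z)+\kappa_{j,j+1}\,|t|^{-w}\xi_j(w)\,\cZ_{j+1}(z)\Big),\qquad w=\ell-2j-1+z .
\]
The second term is absent when $j=r$.
\end{enumerate}
\end{Prop}

\begin{proof}
The transformation rules are immediate. The induced system $\tilde f(z)^{(j)}$ is $|t|^{-j}$ times the system built in the same way from $f(z)^{(j)}$ and $\phi_j^\circ$. By this and the equivariance of the Ikeda transform, it suffices to treat $j=0$.

(i) Let $X$ and $Z$ be as in \eqref{E:adm}. We may take $y\in X_\infty$ with $\|y\|_h\ll1$. Only $e\in L_h$ contribute, and $R_h(X+eD)\ll1+\|e\|_h$. The first estimate in \eqref{E:adm} now follows from \eqref{E:strong} and Lemma \ref{L:sum}.

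In the terms with $e\in Z^\perp$, replace $f(z)_{X+eD}$ by $f(z)_{X+Z+eD}$. By the same two results, the error is $\ll e^{(m-N)\mu}$. The resulting coefficient $a(e)$ is $\ll(e^\mu(1+\|e\|_h))^C$ on $L_h$, and on $Z^\perp$ it is invariant under translation by $Z$. So Lemma \ref{L:sum} applies, and its main term integrates over $[X]$ to $\tilde f(z)_{X+Z}$.

(ii) Consider the theta series of $\omega(tg)\tilde\phi$, a sum over $(e,x)\in V\times V^n$. Integration over the part of $U$ in the Siegel unipotent radical imposes the conditions $(e,e)=0$ and $x\in(e^\perp)^n$. The part of $U$ in the Siegel Levi factor acts by $x_i\mapsto x_i+eu_i$, and integration over it produces $\theta_{eD}$. So the constant term is $|t|^{m/2}\tilde f(0)_0$. The same computation for each $V_i$ identifies the other members of the two systems. Finally, $J$ commutes with integration over $[U]$.

(iii) The term $e=0$ of $\tilde f(z)_0$ gives $\cZ_0(z)$. Group the other terms according to the line $eD$, and apply \eqref{E:iw} with
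\[
A(X)=\sum_{0\ne e\in X\cap L_h}\exp(-\pi t^2\|e\|_h^2),\qquad\nu=\ell+z .
\]
We have $\cM_{01}(A)=\kappa_{01}|t|^{-w}\xi_0(w)$. Absolute convergence follows from the same computation with absolute values.
\end{proof}

\section{\bf Siegel Eisenstein Series}

\subsection{\bf Constant terms.}
Let $I_n(s)$ be the representation of $G_n(\A)$ obtained by normalized induction from the character $\chi|\cdot|^s$ of the Siegel parabolic. As in \cite{GQT}, we use smooth sections, and we choose the maximal compact subgroups of the $G_n$ compatibly. We have $\Phi(\phi)\in I_n(s_0)$, and $\Phi_s(\phi)\in I_n(s)$ denotes the standard section through it.

The intertwining operator $M(s):I_n(s)\to I_n(-s)$ satisfies
\[
M(-s)M(s)=1,\qquad E(s,\Phi)=E(-s,M(s)\Phi).
\]
Both $M(s)$ and $E(s,\cdot)$ are holomorphic at the unitary point $s=0$.

For a section $\Phi$ of $I_{n+1}(s)$, and with $\rho=(n+1+\epsilon_0)/2$, one has
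\begin{equation}\label{E:ct}
\begin{aligned}
E(s,\Phi)_U(tg)={}&|t|^{\rho+s}E(\tfrac12+s,\Phi|_{G_n})(g)\\
&+|t|^{\rho-s}E(\tfrac12-s,(M(s)\Phi)|_{G_n})(g).
\end{aligned}
\end{equation}
See \cite[\S\S8.3, 9.2]{GQT}; the reason is the same for every $D$. The stabilizer of an isotropic line has two orbits on maximal isotropic subspaces. The closed orbit gives the first term. The open orbit gives a term proportional to $|t|^{\rho-s}$, which the functional equation then identifies.

It follows that $E(s,\cdot)$ has at most a simple pole at every point of $\frac12\mathbb Z_{>0}$. Indeed, every standard section on $G_n$ is the restriction of one on $G_{n+1}$. We may solve \eqref{E:ct} for its first term by using two values of $t$. The determinant has a simple zero at $s=0$, and no zero for $s>0$. Now use induction, starting from holomorphy at $0$.

\subsection{\bf The known cases.}

\begin{Thm}\label{T:known}
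Suppose that $\ell\le0$ is an integer, that $V\ne0$, and that $H$ is neither $\OO_1$ nor $\OO_{1,1}$. Then $E(s,\Phi_s(\phi))$ is holomorphic at $s_0$, with value $2J(\phi)$.
\end{Thm}

For commutative $D$ this is the first term identity, as collected in \cite[Theorems 7.1, 7.3(ii), 7.4]{GQT}. For noncommutative $D$ it is due to Yamana \cite{Y2}. When $r>0$, the regularized integral in these sources is
\[
c^{-1}\int_{[H]}\theta(g,h;\omega(\mathfrak z)\phi)\,dh .
\]
Here $\mathfrak z$ is a Hecke operator for $H$ which makes the integrand rapidly decreasing, and $c\ne0$ is its eigenvalue on the constants. By Lemma \ref{L:J}(i), this integral is $J(\phi)$.

By the same references, $J(\phi)=A_0(\phi)$ when $H=\OO_1$, and $J(\phi)$ is a constant multiple of $A_1(\phi)$ when $H=\OO_{1,1}$. Our proofs use only the case $\ell=0$ of Theorem \ref{T:known}.

\begin{Lem}\label{L:M}
If $\ell=0$ in Theorem \ref{T:known}, then $M(0)$ is the identity on the image of $\Phi$, and $M'(0)$ preserves this image.
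\end{Lem}

\begin{proof}
For commutative $D$, this is \cite[Lemma 6.3]{GQT}. Let $D$ be noncommutative. At a place which does not split in the center, $D_v$ is a matrix algebra. By Morita equivalence, the local objects are then those of \cite[\S5]{GQT} at $s=0$. At a split place, $G_n(F_v)$ is an inner form of a general linear group, and the local component of $I_n(0)$ is irreducible because it is unitarily induced \cite{Se,BR}. A suitably normalized local intertwining operator is therefore holomorphic and scalar at $0$.

So the image of $\Phi$ is irreducible and occurs once in $I_n(0)$. By \cite[Lemma 5.4]{GQT} and the Leibniz rule, $M'(0)$ preserves it. The operator $M(0)$ acts on it by a scalar. The functional equation forces this scalar to be $1$, since $E(0,\Phi(\phi))=2J(\phi)$ is not identically zero, by Lemma \ref{L:J}(ii).
\end{proof}

\subsection{\bf The section $\Psi_s$.}
From now on, $V$ is as in Theorem \ref{T:known} and $\ell\ge0$ is an integer. The conditions on $V$ hold automatically if $\ell\ge1$. Put
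\[
\phi^\sharp=(\phi^\circ)^{\otimes\ell}\otimes\phi_0\in\Sw(V(\A)^{n+\ell}),
\]
so that $\Phi(\phi^\sharp)\in I_{n+\ell}(0)$. Define
\begin{equation}\label{E:Psi}
\Psi_s(\phi)=\tfrac12\big(\Phi_s(\phi^\sharp)+M(-s)\Phi_{-s}(\phi^\sharp)\big)\big|_{G_n}\in I_n(s_0+s),
\end{equation}
and put $\cE(s,\phi)=E(s_0+s,\Psi_s(\phi))$. We note three properties.

(a) If $\ell=0$, then $M(s)\Psi_s(\phi)=\Psi_{-s}(\phi)$ and $\cE(0,\phi)=2J(\phi)$.

(b) If $\ell\ge1$ and $\phi$ is $K$-invariant, then $\Psi_s(\tilde\phi)|_{G_n}=\Psi_s(\phi)$.

(c) Let $\ell\ge1$. By Lemma \ref{L:M}, $M'(0)\Phi(\phi^\sharp)=\Phi(\phi')$ for some $\phi'$. Put $\phi^\dagger(x)=\phi'(0,x)$ for $x\in V(\A)^n$. On the maximal compact subgroup we have $\Psi_s(\phi)=\Phi(\phi)-\frac s2\Phi(\phi^\dagger)+O(s^2)$. Since the pole at $s_0$ is at most simple,
\begin{equation}\label{E:EA}
\cE(s,\phi)=A_{-1}(\phi)s^{-1}+A_0(\phi)-\tfrac12A_{-1}(\phi^\dagger)+O(s).
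\end{equation}

\section{\bf Proof of Theorem \ref{T:SW}}

\subsection{\bf Strategy.}
For $1\le\ell\le r$, put $R(\phi)=\kappa_{0\ell}J(\phi_\ell)$ and
\begin{equation}\label{E:beta}
\beta_\ell=\CT_{w=0}\,\xi_0(w)-\sum_{j=1}^{\ell-1}\frac{\xi_j'(-j)}{\xi_j(-j)} .
\end{equation}
We shall see that the denominators are nonzero. For $\ell>r$, put $R(\phi)=0$ and $\beta_\ell=0$. We prove that, for every integer $\ell\ge1$,
\begin{equation}\label{E:main}
\cE(s,\phi)=R(\phi)s^{-1}+J(\phi)+\beta_\ell R(\phi)+O(s).
\end{equation}
Together with \eqref{E:EA} and Theorem \ref{T:exp}, this gives Theorem \ref{T:SW}. It also gives $A_{-1}=0$ and $J=A_0$ when $\ell>r$.

We keep $V$ fixed and use induction on $\ell$. We may assume that $\phi$ is $K$-invariant. The function $\tilde\phi$ of \S\ref{SS:add} belongs to the case $\ell-1$. Fix $g\in G_n(\A)$, and write $J$, $R$ and $\cE(s)$ for the values of $J(\phi)$, $R(\phi)$ and $\cE(s,\phi)$ at $g$.

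\subsection{\bf Base step.}
Let $\ell=1$. We take the constant term along $U$ of the identity $\cE(0,\tilde\phi)=2J(\tilde\phi)$, evaluate it at $tg$, and divide by $|t|^{m/2}$.

Write $\cE(s)=\sum_i\cE_is^i$. By \eqref{E:ct}, (a) and (b), the left side gives
\[
\big(|t|^s\cE(s)+|t|^{-s}\cE(-s)\big)\big|_{s=0}=2\big(\cE_0+\cE_{-1}\log|t|\big).
\]
By Propositions \ref{P:add} and \ref{P:system}(ii), the right side gives
\[
2\big(\cZ_0(z)+\kappa_{01}|t|^{-z}\xi_0(z)\cZ_1(z)\big)\big|_{z=0}=2\big(J+(\beta_1+\log|t|)R\big).
\]
Here we used $\xi_0(z)=-z^{-1}+\beta_1+O(z)$. If $r=0$, the term with $\cZ_1$ is absent and $R=0$. Comparing the two polynomials in $\log|t|$ gives \eqref{E:main}.

\subsection{\bf Inductive step.}
Let $\ell\ge2$. Take the constant term along $U$ of \eqref{E:main} for $\tilde\phi$, evaluate it at $tg$, and divide by $|t|^{m/2}$. Every Laurent coefficient which occurs below has the form
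\[
P_1(\log|t|)+|t|^{1-\ell}P_2(\log|t|)
\]
with polynomials $P_1$ and $P_2$. Since $\ell\ne1$, the first summand is uniquely determined. We call it the \emph{main part}. By \eqref{E:ct} and (b), the main part of the Eisenstein side is $|t|^s\cE(s)$.

Suppose first that $\ell\le r$. By Propositions \ref{P:add}(ii) and \ref{P:system}(ii), the terms $J(\tilde\phi)$ and $R(\tilde\phi)$ give the values at $z=0$ of the holomorphic functions
\begin{equation}\label{E:two}
\tilde\cZ_0(z)-\kappa_{0,\ell-1}z^{-1}\tilde\cZ_{\ell-1}(z)\qquad\text{and}\qquad\kappa_{0,\ell-1}\tilde\cZ_{\ell-1}(z).
\end{equation}
By Proposition \ref{P:add}(iii),
\begin{align*}
\tilde\cZ_0(z)&=\cZ_0(z)+\kappa_{01}|t|^{1-\ell-z}\xi_0(\ell-1+z)\cZ_1(z),\\
\tilde\cZ_{\ell-1}(z)&=|t|^{1-\ell}\cZ_{\ell-1}(z)+\kappa_{\ell-1,\ell}|t|^{-z}\xi_{\ell-1}(1-\ell+z)\cZ_\ell(z).
\end{align*}
Put $b(z)=\kappa_{0,\ell-1}\kappa_{\ell-1,\ell}\,\xi_{\ell-1}(1-\ell+z)$, which is holomorphic at $0$. The main parts of the functions \eqref{E:two} are
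\[
\cZ_0(z)-z^{-1}|t|^{-z}b(z)\cZ_\ell(z)\qquad\text{and}\qquad|t|^{-z}b(z)\cZ_\ell(z).
\]
The first must be holomorphic at $0$, and $\cZ_0$ has residue $\kappa_{0\ell}\cZ_\ell(0)$ there. So
\[
(b(0)-\kappa_{0\ell})\,J(\phi_\ell)(g)=0\qquad\text{for all $\phi$ and $g$.}
\]
Since $\dim V_\ell=n+\epsilon_0-\ell\le n$, Lemma \ref{L:J}(ii) shows that $b(0)=\kappa_{0\ell}$. In particular $\xi_{\ell-1}(1-\ell)\ne0$. The two main parts therefore take the values
\[
J+\Big(\log|t|-\frac{b'(0)}{b(0)}\Big)R\qquad\text{and}\qquad R
\]
at $z=0$. The induction hypothesis now gives
\[
|t|^s\cE(s)=Rs^{-1}+J+\Big(\log|t|+\beta_{\ell-1}-\frac{b'(0)}{b(0)}\Big)R+O(s).
\]
Since $\beta_\ell=\beta_{\ell-1}-b'(0)/b(0)$, this is \eqref{E:main} when $t=1$.

Suppose now that $\ell>r$. If $\ell=r+1$, then \eqref{E:two} still applies, but $\tilde\cZ_{\ell-1}=|t|^{1-\ell}\cZ_r$ has main part zero. If $\ell>r+1$, then $J(\tilde\phi)$ gives $\tilde\cZ_0(0)$, and $R(\tilde\phi)=0$. In both cases the two main parts are $\cZ_0(0)=J$ and $0$. So $\cE(s)=J+O(s)$. This completes the proof. \qed

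\subsection{\bf An example.}
The constants can be checked in a classical case. Let $V$ be the symplectic plane over $\Q$ with its standard lattice, and take $n=2$ and $\phi=\phi^\circ\otimes\phi^\circ$. Then $\ell=r=1$, and
\[
\kappa_{01}=\frac6\pi,\qquad\xi_0(w)=\pi^{-w/2}\Gamma(w/2)\zeta(w),\qquad\beta=\frac{\gamma_E-\log4\pi}2,
\]
where $\gamma_E$ is Euler's constant. The set $[H]_p$ is the part $y\le Y=e^{2T_1}$ of the usual fundamental domain. An element of $G_2=\OO_{2,2}$ gives two points $\tau_i=x_i+\sqrt{-1}\,y_i$ of the upper half plane, and
\[
\cE(s,\phi)=\frac12\Big(1+\frac{\xi_0(2+2s)}{\xi_0(2-2s)}\Big)\big(E(\tau_1,1+s)+E(\tau_2,1+s)\big).
\]
By Kronecker's limit formula, Theorems \ref{T:exp} and \ref{T:SW} give
\[
\int_{y\le Y}\theta\,\frac{dx\,dy}{y^2}=\log Y-\log\big(4\pi e^{-\gamma_E}y_1y_2|\eta(\tau_1)\eta(\tau_2)|^4\big)+O(Y^{-N}).
\]
This agrees with the value recorded in \cite[\S2]{FP}, including the additive constant.

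\section{\bf Rallis Inner Product Formula}

\subsection{\bf Doubling.}
Let $D$ be commutative. We use the setting of \cite[\S11]{GQT}. Let $W$ be a $-\epsilon$-Hermitian space of dimension $n$, other than the split binary quadratic space. Let $\pi$ be an irreducible cuspidal representation of $G(W)$. Its theta lift $\Theta_V(\pi)$ is spanned by the functions $\theta(\varphi,f)$, where $f\in\pi$ and $\varphi$ lies in the Weil representation of the pair $(G(W),H)$.

Doubling maps $G(W)\times G(W)$ into $G_n$. It attaches to $\varphi_1,\varphi_2$ a function $\phi=\varphi_1\boxtimes\overline{\varphi_2}\in\Sw(V(\A)^n)$, and these functions span a dense subspace. For $f_1,f_2\in\pi$ and a function $A$ of moderate growth on $[G_n]$, put
\[
\langle A\rangle=\int_{[G(W)]^2}A(g_1,g_2)\,\overline{f_1(g_1)}\,f_2(g_2)\,\chi^{-1}(\det g_2)\,dg_1\,dg_2 .
\]
Then
\begin{equation}\label{E:seesaw}
\langle\theta(\cdot,h;\phi)\rangle=\theta(\varphi_1,f_1)(h)\,\overline{\theta(\varphi_2,f_2)(h)} .
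\end{equation}
Moreover, with $Z^*$ the normalized doubling zeta integral of \cite[\S11.6]{GQT},
\[
\langle E(s,\Phi)\rangle=L(s+\tfrac12,\pi\times\chi)\,Z^*(s,\Phi,f_1,f_2).
\]

\subsection{\bf The inner product.}

\begin{Thm}\label{T:Rallis}
Suppose that $\ell\ge1$. No assumption is made on the first occurrence of $\pi$.
\begin{enumerate}
\item[(i)] If $r\ge1$ and $p$ is as in Theorem \ref{T:exp}, then
\[
\int_{[H]_p}\theta(\varphi_1,f_1)\,\overline{\theta(\varphi_2,f_2)}\,dh=\sum_{j=0}^rc_j(p)\langle J(\phi_j)\rangle+O(e^{-NT_r}).
\]
If $\ell\le r$, the purely polynomial part of the sum is
\[
\CT_{s=0}\ e^{(p(\ell)-\beta)s}\,L(s_0+s+\tfrac12,\pi\times\chi)\,Z^*(s_0+s,\Psi_s(\phi),f_1,f_2).
\]
\item[(ii)] Suppose that $\Theta_V(\pi)$ consists of square-integrable forms. This holds if $\ell>r$, or if the lift of $\pi$ to the complementary space $V_\ell$ is zero. Then
\[
\int_{[H]}\theta(\varphi_1,f_1)\,\overline{\theta(\varphi_2,f_2)}\,dh=\Big(L(s+\tfrac12,\pi\times\chi)\,Z^*(s,\Phi_s(\phi),f_1,f_2)\Big)\Big|_{s=s_0},
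\]
and the product on the right is holomorphic at $s_0$.
\end{enumerate}
\end{Thm}

\begin{proof}
(i) Pair Theorem \ref{T:exp} with the cusp forms, and use \eqref{E:seesaw} and Theorem \ref{T:SW}. The pairing is permitted because the error term has polynomial growth in $g$.

(ii) We first check the two sufficient conditions. Suppose that $\ell\le r$ and that the lift to $V_\ell$ vanishes. By Rallis' tower property, so does the lift to $V_j$ for every $j\ge\ell$. The truncated inner products for such $V_j$ are then identically zero. So the functional $\langle J(\cdot)\rangle$ vanishes on a dense subspace of $\Sw(V_j(\A)^n)$, by Theorem \ref{T:exp} for $V_j$, or directly if $V_j$ is anisotropic. By continuity it vanishes everywhere.

Thus, under either condition, $\langle J(\phi_j)\rangle=0$ for all $j$ with $\ell\le j\le r$. Take $\varphi_1=\varphi_2$, $f_1=f_2$ and $p(j)=jT$. By \S\ref{SS:pf}, the truncated norm has a finite limit. Hence the lift is square-integrable.

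Now assume that $\Theta_V(\pi)$ is square-integrable. For $p(j)=jT$, the truncated inner product tends to the full one, for all choices of data. By \S\ref{SS:pf}, the limit is $\langle J(\phi)\rangle$, and $\langle R(\phi)\rangle=0$. Since $R=A_{-1}$, continuity shows that $\langle A_{-1}(\cdot)\rangle$ vanishes on all of $\Sw(V(\A)^n)$, and in particular at $\phi^\dagger$. So $\langle E(s,\Phi_s(\phi))\rangle$ is holomorphic at $s_0$. By \eqref{E:EA} and \eqref{E:main}, its value there is $\langle A_0(\phi)\rangle=\langle J(\phi)\rangle$.
\end{proof}

When $\Theta_V(\pi)$ is cuspidal, part (ii) is \cite[Theorem 1.2(i)]{GQT}. The factor $[E:F]$ appears there because that paper uses the Tamagawa measure on $[H]$.

\begin{thebibliography}{GQT}
\bibitem[Ar]{Ar} J. Arthur, \emph{A trace formula for reductive groups II: applications of a truncation operator}, Compositio Math. 40 (1980).
\bibitem[BR]{BR} A. I. Badulescu and D. Renard, \emph{Unitary dual of $\GL(n)$ at archimedean places and global Jacquet--Langlands correspondence}, Compositio Math. 146 (2010).
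\bibitem[Ch]{Ch} P.-H. Chaudouard, \emph{Sur une variante des troncatures d'Arthur}, in Geometric Aspects of the Trace Formula, Springer, 2018.
\bibitem[FP]{FP} I. Florakis and B. Pioline, \emph{On the Rankin--Selberg method for higher genus string amplitudes}, arXiv:1602.00308.
\bibitem[GQT]{GQT} W. T. Gan, Y. Qiu and S. Takeda, \emph{The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. 198 (2014), 739--831. Numbering as in arXiv:1207.4709.
\bibitem[GT]{GT} W. T. Gan and S. Takeda, \emph{On the regularized Siegel--Weil formula (the second term identity) and non-vanishing of theta lifts from orthogonal groups}, J. Reine Angew. Math. 659 (2011).
\bibitem[Ge]{Ge} J. R. Getz, \emph{Summation formulae for quadrics}, preprint, 2022.
\bibitem[Gr]{Gr} D. Grayson, \emph{Reduction theory using semistability}, Comment. Math. Helv. 59 (1984).
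\bibitem[Gu]{Gu} A. Gutierrez Terradillos, \emph{A truncated Siegel--Weil formula and Borcherds forms}, arXiv:2207.13961.
\bibitem[I1]{I1} A. Ichino, \emph{On the regularized Siegel--Weil formula}, J. Reine Angew. Math. 539 (2001).
\bibitem[I2]{I2} A. Ichino, \emph{A regularized Siegel--Weil formula for unitary groups}, Math. Z. 247 (2004); \emph{On the Siegel--Weil formula for unitary groups}, Math. Z. 255 (2007).
\bibitem[Ik]{Ik} T. Ikeda, \emph{On the residue of the Eisenstein series and the Siegel--Weil formula}, Compositio Math. 103 (1996).
\bibitem[JLR]{JLR} H. Jacquet, E. Lapid and J. Rogawski, \emph{Periods of automorphic forms}, J. Amer. Math. Soc. 12 (1999).
\bibitem[KR1]{KR1} S. Kudla and S. Rallis, \emph{On the Weil--Siegel formula}, I and II, J. Reine Angew. Math. 387 and 391 (1988).
\bibitem[KR2]{KR2} S. Kudla and S. Rallis, \emph{A regularized Siegel--Weil formula: the first term identity}, Ann. of Math. 140 (1994).
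\bibitem[Lu]{Lu} H. Lu, \emph{The Siegel--Weil formula for unitary groups: the second term range}, arXiv:1908.11222.
\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral Decomposition and Eisenstein Series}, Cambridge Univ. Press, 1995.
\bibitem[Se]{Se} V. S\'echerre, \emph{Proof of the Tadi\'c conjecture (U0) on the unitary dual of $\GL_m(D)$}, J. Reine Angew. Math. 626 (2009).
\bibitem[We1]{We1} A. Weil, \emph{Sur la formule de Siegel dans la th\'eorie des groupes classiques}, Acta Math. 113 (1965).
\bibitem[We2]{We2} A. Weil, \emph{Adeles and Algebraic Groups}, Birkh\"auser, 1982.
\bibitem[Y1]{Y1} S. Yamana, \emph{On the Siegel--Weil formula: the case of singular forms}, Compositio Math. 147 (2011).
\bibitem[Y2]{Y2} S. Yamana, \emph{The Siegel--Weil formula for unitary groups}, Pacific J. Math. 264 (2013).
\bibitem[Y3]{Y3} S. Yamana, \emph{On the Siegel--Weil formula for quaternionic unitary groups}, Amer. J. Math. 135 (2013).
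\bibitem[Za]{Za} D. Zagier, \emph{The Rankin--Selberg method for automorphic functions which are not of rapid decay}, J. Fac. Sci. Univ. Tokyo 28 (1981).
\end{thebibliography}

\end{document}
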